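# Torsion Primes and Sporadic Points of Small Degree on $X_1(p)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a number field of degree $d$, with a rational point of prime order $p$. We prove that $p\ll_\varepsilon d^{9/7+\varepsilon}$. The bounds of Merel and Oesterlé are exponential in $d$, and the conjectured bound is linear. In terms of modular curves, every non-cuspidal point of $X_1(p)$ has degree $\gg_\varepsilon p^{7/9-\varepsilon}$.

## 1. Introduction and Results

Smith [Sm] showed that supersingular reduction above $p$ forces the field of a point of order $p$ to be highly ramified, and hence to have large degree. Our aim is to bound this degree from below with no hypothesis on the reduction.

Throughout, $K$ is a number field of degree $d$, $E/K$ is an elliptic curve, and $P\in E(K)$ has prime order $p$. We write $h$ for the absolute logarithmic height of $j(E)$.

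**Theorem 1.1.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that $p\le C_\varepsilon\, d^{9/7+\varepsilon}$.*

The exponent cannot be less than $1$, because $X_1(p)$ has a CM point of degree $(p-1)/3$ when $p\equiv1 \pmod 3$. We do not reach the conjectured exponent $1$, and we treat only points of prime order.

The first half of the proof is the following statement, which holds in nearly the whole conjectural range.

**Theorem 1.2.** *Fix $\eta>0$. If $p$ is large and $d\le p^{1-\eta}$, then $h\gg_{\eta,\varepsilon}p^{3-\varepsilon}/d^2$.*

We prove it in Section 4 by integrating products of weight one Eisenstein series $\ell$-adically. Sections 5 and 6 give a height inequality on the square of a modular curve, which becomes useful once $h$ is this large. In Section 7 we play that inequality against Kato's theorem to obtain Theorem 1.1.

From now on $\eta>0$ is fixed, $p$ is large, $K$ is the residue field of $(E,P)\in X_1(p)$, and
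$$R:=p/d\ge p^{\eta}.$$
Implied constants may depend on $\eta$. The notation $A\lesssim B$ means that $A\ll_\varepsilon p^\varepsilon B$ for every $\varepsilon>0$.

## 2. Previous Work and Motivation

After the work of Mazur and Kamienny, Merel [Me] bounded $p$ in terms of $d$. Oesterlé's refinement $p\le(1+3^{d/2})^2$ is proved in [DKSS], and Yap [Ya] recently gave a new proof of Merel's theorem. Lozano-Robledo [LR] conjectures that $p\ll d$, and this conjecture is one of the motivations of [Sm].

Nearly linear bounds are known in special families. These include integral $j$-invariants [HS], CM curves [CP], potentially supersingular reduction above $p$ (see [LR], [Sm]), and rational $j$-invariants [Bo]. According to [Tu, §1.4], Alpöge and a collaborator have announced a form of Serre's uniformity that would give $p\ll d^4$. We make no use of that announcement.

Several of our ideas are borrowed.

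- Lemma 4.1 is the averaging argument of Hindry–Silverman and Elkies.
- The Eichler–Shimura operator in Section 4 is familiar from [DKSS], and the estimate for minors there is modelled on Laurent's interpolation determinants.
- Lemma 5.1 is in the spirit of Clozel and Ullmo's work on correspondences commuting with Hecke operators.
- Lemma 6.1 is Elkies's construction of central $k$-curves.
- Section 6 combines Mumford's gap principle, Vojta's divisors on the square of a curve, and Bost's method of slopes.

## 3. Background on Modular Curves

Let $H$ be a subgroup of $(\mathbb Z/p)^\times/\pm1$, with quotient $G$ of order $\gamma$. Put $X_H=X_1(p)/H$ and $I=(p-1)\gamma$. The genus $g$ of $X_H$ satisfies $g\asymp I$.

There are $\gamma$ *rational cusps* $c\in G$, given by $(\mathbb G_m/t^{p\mathbb Z},t^c)$. The other $\gamma$ cusps are given by $(\mathbb G_m/t^{\mathbb Z},\zeta_p^c)$. In both cases $t$ is a local parameter.

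Let $\mathcal X_H$ be the Deligne–Rapoport model with the component mod $p$ that misses the rational cusps deleted. It is smooth over $\mathbb Z$ with geometrically irreducible fibres, and it is proper over $\mathbb Z[1/p]$. Call an algebraic point *integral* if it extends to $\mathcal X_H$.

The point $(E,P)$ is integral. Indeed, above $p$ the curve becomes semistable over an extension with ramification index at most $6d<p-1$, where the formal group has no point of order $p$.

Hecke correspondences act by $T_n(E,P)=\sum(E/C,P)$, summed over subgroups $C$ of order $n$ not containing $P$. We put $U=T_p$ and $\langle a\rangle(E,P)=(E,aP)$. For $p\nmid mn$,
$$T_mT_n=\sum_{f\mid(m,n)}f\langle f\rangle T_{mn/f^2},\qquad T_n^t=\langle n\rangle^{-1}T_n.\tag{3.1}$$

Let $J$ be the Jacobian of $X_H$. By Manin–Drinfeld, we can map divisors of any degree to $J(\overline{\mathbb Q})\otimes\mathbb R$ by sending the cusps to $0$. We write $\langle\ ,\ \rangle$ and $\|\ \|$ for the Néron–Tate pairing and norm. After complexification this space is an orthogonal sum of eigenspaces, indexed by the newforms $f=\sum a_nq^n$. We have $|a_n|\le\tau(n)\sqrt n$.

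We use two deep results.

**Theorem 3.1** (Kato [Ka, Cor. 14.3]). *If $L(f,1)\ne0$, then the $f$-eigenspace of $J(\mathbb Q)\otimes\mathbb C$ is zero.*

**Theorem 3.2** (Borisov–Gunnells [BG]). *For $p\nmid a$, let $s_a=\frac1{2\pi i}\partial_z\log\vartheta(a/p,\tau)$, where $\vartheta$ is the odd Jacobi theta function. This is an Eisenstein series of weight one on $\Gamma_1(p)$. Modulo Eisenstein series, each product $s_as_b$ lies in the span of the newforms with $L(f,1)\neq0$.*

The $s_a$ are defined over $\mathbb Z[\zeta_p,1/2p]$. At the rational cusp $c$, the differential attached to $s_as_b$ has residue $p\,B_1(ac/p)B_1(bc/p)$, where $B_1(x)=\{x\}-\frac12$.

## 4. The Primes of Bad Reduction

In this section $H$ is trivial, and $D$ is the sum of the $d$ conjugates of $(E,P)$. For a rational cusp $c$, let $\log n_c$ be the intersection number of $D$ and $c$ on $\mathcal X_H$. Each $n_c$ is a positive integer, and any given prime divides at most $d$ of them.

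**Lemma 4.1.** *We have $h\gg R$. Moreover $\log n_c\ll dh/p^2$ for each $c$, and $\sum_c\log n_c\gg dh/p$. In particular $E$ has no CM, and $n_c>1$ for $\gg p$ cusps $c$.*

*Proof.* Let $\lambda_v$ be the Néron function at the place $v$, and put $w_v=[K_v:\mathbb Q_v]/d$. Let $\epsilon_v$ be $1$ if $v\mid\infty$ and $0$ otherwise. We claim that there are an even function $\lambda_v^*$ on $\mathbb Z/p$ with nonnegative Fourier coefficients, and a class $b_v$, such that

- $\lambda_v(aP)\ge\lambda_v^*(a)-O(\epsilon_v/p)$ for $a\ne0$;
- $\lambda_v^*(0)\ll\log^+|j|_v+\epsilon_v\log p$;
- the Fourier coefficient at $b_v$ is $\gg\log^+|j|_v+\epsilon_v$.

If $v$ is finite and $|j|_v\le1$, take $\lambda_v^*=0$. If $v$ is finite and $|j|_v>1$, define $b_v$ by $|P|=|q|^{b_v/p}$ on the Tate curve, and take $\lambda_v^*(a)=\frac12B_2(\{ab_v/p\})\log|j|_v$.

If $v\mid\infty$, smooth $\lambda_v$ by the heat kernel for time $1/p$. The Fourier coefficients become $e^{-|\xi|^2/p}/(2\pi|\xi|^2)$, for $\xi\neq0$ in the dual lattice scaled to covolume one. A shortest $\xi$ supplies $b_v$. This proves the claim.

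For $a\ne0$ we have $\sum_vw_v\lambda_v(aP)=0$. Multiplying by $1+\cos(2\pi ab/p)$ and summing over $a\ne0$ gives
$$\sum_{b_v=\pm b}w_v(\log^+|j|_v+\epsilon_v)\ll\frac{h+\log p}{p}\quad\text{for every } b.$$

A single infinite place now shows that $h\gg p/d$. The infinite places, together with the places where $b_v=0$, contribute $O(dh/p)=o(h)$ to $h$. Finally, $\log n_c=\frac dp\sum w_v\log|j|_v$, summed over the Tate places with $b_v=\pm c$. ∎

*Proof of Theorem 1.2.* **Choice of $\ell$.** Put $\rho_a=\#\{c:n_c\ne n_{ac}\}$, so that $\rho_{ab}\le\rho_a+\rho_b$. For a suitable $A=A(\eta)$, at least $p^{1-\eta/2}$ odd integers $a<p/2$ have no prime factor above $(\log p)^A$. If $n_c>1$, then at most $d$ of them satisfy $n_{ac}=n_c$. So one of them has $\rho_a\gg p$. Hence there is an odd prime $\ell\le(\log p)^A$ with $\rho_\ell\gg p/\log p$.

Put $y_c=\log_\ell(n_c/n_{c/\ell})$, where $\log_\ell\ell=0$. The number $\rho$ of nonzero $y_c$ is at least $\rho_\ell-2d\gg p/\log p$. By Lemma 4.1, each nonzero $y_c$ has valuation $\lesssim dh/p^2$.

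**A matrix of integrals.** Let $D'=T_\ell D-D-\ell\langle\ell\rangle D$. By the Eichler–Shimura relation, $D'$ has degree zero in every residue disc mod $\ell$. A differential with at most simple poles at the cusps can therefore be integrated over $D'$ term by term in each disc. Put
$$M_{ab}=\int_{D'}s_as_b\qquad(1\le a,b<p/2).$$

A newform with $L(f,1)\ne0$ has integral zero, by Theorem 3.1.

Let $\phi$ be a modular unit, with order $m_c$ at the rational cusp $c$. Then $\phi(D')=\phi'(D)$, where
$$\phi'(x)=\frac{\phi(T_\ell x)}{\phi(x)\,\phi(\langle\ell\rangle x)^\ell}.$$
Near a rational cusp $c$, the correspondence $T_\ell$ sends $t$ to the point $t^\ell$ near $c$ and the $\ell$ points $t^{1/\ell}$ near $\ell c$. Near the other cusps, the roles of $c$ and $\ell c$ are exchanged.

So $\phi'$ has order $(\ell-1)(m_c-m_{\ell c})$ and leading coefficient $\pm1$ at each rational cusp $c$, and it has no other zeros or poles. Its divisor on $\mathcal X_H$ therefore has no vertical part. It follows that
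$$\int_{D'}d\log\phi=(\ell-1)\sum_cm_cy_c.$$

The differentials $d\log\phi$ span the Eisenstein space. Theorem 3.2 now gives
$$M=p(\ell-1)\,B\,\mathrm{diag}(y_c)\,B^t,\qquad B=\big(B_1(ac/p)\big)_{a,c}.$$
Here $\det B=\pm\prod_{\chi\text{ odd}}\frac12B_{1,\chi}\ne0$, and its valuation is $O(p\log p)$ by Hadamard's inequality. Thus some $\rho\times\rho$ minor of $M$ has valuation
$$\lesssim\rho\,dh/p^2+p.\tag{4.1}$$

**The matrix is close to one of small rank.** Take a residue disc with integral parameter $z$, centred at the cusp if there is one. Let $\alpha_1,\dots,\alpha_e$ and $\beta_1,\dots,\beta_e$ be the parameters of the positive and negative parts of $D'$. Over all discs, $\sum e=(\ell+1)d$.

The polynomials $\prod(1-\alpha_iT)$ and $\prod(1-\beta_iT)$ have unramified coefficients and are congruent to $1$ mod $\ell$. Expanding their logarithms shows that $\frac1n\sum(\alpha_i^n-\beta_i^n)$ has valuation at least $n/2e$.

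So, modulo $\ell^k$, the contribution of this disc is an integral bilinear form in the expansions of $s_a$ and $s_b$ modulo $z^{2ke}$. Hence $M$ is congruent mod $\ell^k$ to an integral matrix of rank at most $2k(\ell+1)d$.

Take $k=\lfloor\rho/(4(\ell+1)d)\rfloor$. Then every $\rho\times\rho$ minor has valuation at least $k\rho/2$. Comparison with (4.1) gives $dh/p^2\gtrsim p/d$. ∎

We record Theorem 1.2 in the form
$$h\gtrsim pR^2.\tag{4.2}$$

## 5. Curves on the Square of a Modular Curve

Let $X=X_H$. In this section a *curve* is a $\mathbb Q$-irreducible curve $C\subset X\times X$. Write $m_1,m_2$ for its degrees over the two factors, and put $m(C)=m_1+m_2$. The diagonal is $\Delta$.

Taking traces on $H^1(X)$, put $|C|^2=\operatorname{tr}(CC^t)$. The Lefschetz and adjunction formulas give
$$C\cdot C'=m_1m_2'+m_2m_1'-\operatorname{tr}(CC'^{\,t}),\qquad -C^2\le2g\,m(C).\tag{5.1}$$

Call $C$ *modular* if the two elliptic curves over its generic point are isogenous.

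**Lemma 5.1.** *If $C$ is neither modular nor a union of fibres, then $m(C)\gtrsim I$.*

*Proof.* After pulling back, we may assume that $H$ is trivial and $m(C)\le p^2$. The Galois group of $\mathbb Q(C)$ acts on the $\ell$-torsion of each of the two elliptic curves through all of $\mathrm{GL}_2(\mathbb F_\ell)$, except for $O(\log p)$ primes $\ell$. So for some $\ell\lesssim1$, both $T_\ell\circ C$ and $C\circ T_\ell$ have irreducible support. They induce the same endomorphism of $J$, because $\mathrm{End}_{\mathbb Q}J_1(p)$ is commutative (Ribet).

Suppose that their supports differ. For generic $x,x'$, the divisors $T_\ell C(x)+CT_\ell(x')$ and $CT_\ell(x)+T_\ell C(x')$ are then distinct and linearly equivalent. The gonality of $X_1(p)$ is $\gg p^2$ [Ab], so $\ell\,m(C)\gg p^2$, as required.

Suppose instead that the supports agree, and let $X^\circ$ be the complement of the cusps. No nonempty finite subset of $X^\circ$ is stable under $T_\ell$ or $T_\ell^t$. Applying this to the non-cuspidal images of the cusps under $C$ and $C^t$ shows that cusps correspond only to cusps.

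Since $T_\ell$ is étale over $X^\circ$, the same remark applies to the branch loci in $X^\circ$ of the two projections from the normalization of $C$. So both projections are étale over $X^\circ$. Then $C$ comes from the commensurator $\mathrm{PGL}_2^+(\mathbb Q)$ and is modular, a contradiction. ∎

A point of $X^\circ$ determines an oriented edge $E\to E/\langle P\rangle$ in the tree of $p$-power isogenies. Modular curves are of two kinds, according to the relative position of their two edges. Let $T_n^\circ$ denote the correspondence of cyclic isogenies of degree $n$, with $p\nmid n$.

*Aligned edges.* The curve is $\langle a\rangle T_n^\circ U^k$ or its transpose.

*Opposite edges.* The two marked subgroups are in duality under the Weil pairing, and Galois acts on them through independent characters. So the curve is the full preimage of a curve $\bar C$ on $X_0(p)^2$. For some $k\geq0$, the curve $\bar C$ has degree $p^k\deg T_n^\circ$ and acts on $J_0(p)$ as $\pm T_n^\circ$ or $\pm w_pT_n^\circ$. If $k=0$, it equals $w_pT_n^\circ$.

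**Definition 5.2.** A *block of length $M$*, where $1\le M\le p^2$, is a correspondence
$$\mathbf T=\langle a\rangle\sum_{n\le M,\ p\nmid n}c_nT_n,\qquad 0\le c_n\le1/M.$$

The components $\langle b\rangle T_n^\circ$ of a block with a given $n$ have total coefficient at most $(Mn)^{-1/2}$. So if we write $\mathbf T=\sum c_CC$, then
$$\sum c_C\,m(C)\lesssim M,\qquad\sum c_C^2\,m(C)\lesssim1,\qquad\sum c_C^3\,m(C)\lesssim1/M.\tag{5.2}$$

**Proposition 5.3.** *For every block and every curve, $\mathbf T\cdot C\lesssim(p+M)\,m(C)$.*

*Proof.* By (5.1) and (5.2), $|\mathbf T|\lesssim M+\sqrt I$. If $C$ is a union of fibres, or if $m(C)\gtrsim I$, then $|C|\lesssim m(C)$ and Cauchy–Schwarz suffices. By Lemma 5.1, we may therefore assume that $C$ is modular and $m(C)\le I$. If $C$ occurs in $\mathbf T$, its self-intersection contributes at most $c_C\,m(C)^2\lesssim M\,m(C)$.

Suppose that $C$ is aligned. Let $\Phi(a,\nu)$ be the intersection number of $\Delta$ with the non-diagonal part of $\langle a\rangle T_\nu$. Put $S=\pm a^{-1}H$, so that $\gamma|S|=p-1$. Counting fixed CM points and fixed cusps, as in the Eichler–Selberg formula, gives
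$$\Phi(a,\nu)\lesssim\gamma\sqrt\nu\;\#\{(t,x):|t|\le2\sqrt\nu,\ x\in S,\ x^2-tx+\nu\equiv0\ (p)\}+\gamma\sum_e e .$$
Here $e\le\sqrt\nu$ runs over the divisors of $\nu$ for which $e$ or $\nu/e$ lies in $S$ mod $p$. We claim that
$$\sum_{n\le M}\Phi(a,nn')\lesssim Mn'(p+M).\tag{5.3}$$

First let $p\nmid n'$. Each pair $(t,x)$ determines $n$ mod $p$. So does each pair $(e,x)$ with $nn'\equiv ex$. These terms contribute $\lesssim\gamma|S|Mn'(1+M/p)$. The terms with $e\in S$ contribute at most $\gamma M\sum_e\gcd(e,n')$, which satisfies the same bound.

Now let $p\mid n'$. Each term of (5.3) is then $\lesssim p\sqrt{nn'}+nn'\ll n'(p+M)$, even if $a$ varies with $n$. This proves (5.3).

We have $T_n\cdot C=C^tT_n\cdot\Delta=T_n^tC\cdot\Delta$. Use whichever expression involves $U$ rather than $U^t$. Then (3.1) and (5.3) give the result.

Suppose finally that $C$ is opposite, with prime-to-$p$ degree $n'$. The projection formula reduces us to $X_0(p)$. If $k\ge1$, the relevant traces are $\lesssim p\sqrt{Mn'}$, while $m(\bar C)\ge pn'$. If $k=0$, the fixed points of $w_pT_\nu$ come from endomorphisms of degree $p\nu$ with trace divisible by $p$, so they number $\lesssim\sqrt{p\nu}+\nu$. Both bounds suffice. ∎

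## 6. A Height Inequality

### 6.1. Setup and Basics

Let $H$ be the group of diamond operators that preserve the Galois orbit of $(E,P)$. From now on $X=X_H$, and $D$ is the image of this orbit on $X$, a closed point of degree $d_0=d/|H|$. The $\gamma$ translates $\langle a\rangle D$ are disjoint, and $\gamma\asymp Rd_0$. Define $\delta$ by
$$\|D\|^2=\delta\,d_0h.$$

**Lemma 6.1.** *After replacing $(E,P)$ by a $K$-isogenous pair, there is a set $W$ of at most $d$ squarefree integers, forming a group modulo squares, with the following property. The divisor $D$ occurs in $\langle a\rangle T_nD$ at most once, and it occurs only if $p\nmid n$ and $n$ is a square times an element of $W$.*

*Proof.* Since $E$ has no CM, its prime-to-$p$ isogeny class is a restricted product of trees. The stabilizer of this class in $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on each tree. The orbit of $E$ there has a centre, which is a vertex or an edge. In each tree, move $E$ to the nearest vertex of the centre. The resulting isogeny is defined over $K$.

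The stabilizer now acts on $E$ only by flipping central edges. This defines $W$ and proves the claim for $p\nmid n$.

Suppose that $p\mid n$ and $\sigma x\in\langle a\rangle T_nx$, with $x\in D$. The edges attached to $x,\sigma x,\sigma^2x,\dots$ would then move along the $p$-tree without backtracking. This is impossible in a finite orbit. ∎

We make this replacement. It does not increase $d$, and (4.2) applies to the new pair.

Let $u$ be the quotient of the discriminants of $E/\langle P\rangle$ and $E$, normalized so that $u=t^{1-p}+\cdots$ at the rational cusps. It has degree $I$ and defines a morphism $\mathcal X_H\to\mathbb P^1_{\mathbb Z}$. Its polar divisor $\Xi$ is supported on the rational cusps.

Let $\mu=I^{-1}dd^c\log^+|u|$, taken away from the poles of $u$. This is a probability measure on $\{|u|=1\}$. Let $G_\infty(x,y)$ be the symmetric Green's function for $\mu$, with singularity $-\log|x-y|$ and with $\mu$-mean zero.

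At a finite place $v$, let $x$ be integral, and let $z$ be a parameter on its residue disc. Put $G_v(x,y)=-\log|z(x)-z(y)|_v$ for $y$ in that disc, and $G_v(x,y)=0$ otherwise.

Write $(x,y)$ for the weighted sum of the $G_v(x,y)$ over all places. Let $-(x,x)$ be the Arakelov degree of the cotangent line at $x$, for the induced metrics. Put $\hat h(y)=(\Xi,y)$. It lies between $0$ and the height of $u(y)$, so $\hat h(y)\ll h(j(y))+\log p$.

Apply the Faltings–Hriljac formula to $x-\Xi/I$ and $y-\operatorname{div}_0(u)/I$. The first divisor is supported on integral points, so it needs no vertical correction. We obtain
$$\langle x,y\rangle=-(x,y)+\frac{\hat h(x)+\hat h(y)}I\qquad(x\text{ integral}).\tag{6.1}$$

**Lemma 6.2.** *We have $G_\infty\ge-O(1/\gamma)$. Each $x\in X(\mathbb C)$ has a chart $z_x:U_x\to\{|z|<1\}$, centred at $x$ and extending to radius $2$, such that*
$$G_\infty(x,\cdot)=\log^+|1/z_x|+O(1)\quad\text{on }X(\mathbb C),$$
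*where the logarithm is read as $0$ outside $U_x$. On $U_x$, the measure $I\mu$ has a potential of size $O(p)$.*

*Proof.* Call a point *thick* if it lies outside the discs $|t|<e^{-4\pi}$ around the cusps. The support of $\mu$ is thick. Within a bounded distance of the thick part, $\log|u|=O(p)$ and the hyperbolic orbifold has bounded geometry.

Write the hyperbolic Green's function as an integral of the heat kernel, and use Selberg's bound $\lambda_1\ge3/16$. On the thick part this gives
$$G^{\rm hyp}\ge-O\Big(\frac{\log p}{I}\Big),\qquad G^{\rm hyp}(x,y)=\sum_{\tilde y}\log^+\frac1{\operatorname{dist}(\tilde x,\tilde y)}+O(1).$$
The sum is over lifts to the upper half plane, counted with their stabilizers.

Now $G_\infty=G^{\rm hyp}-\phi(x)-\phi(y)+\int\phi\,d\mu$, where $\phi=\int G^{\rm hyp}d\mu$. The measure $\mu$ comes from $X_0(p)$, so $\gamma\phi$ is the corresponding potential on $X_0(p)$. That potential is $O(1)$ on the thick part, by Jensen's formula and the bound on $\log|u|$.

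For the charts, take discs of a fixed small radius. Use the coordinate $t$ near a cusp, the quotient coordinate near an elliptic point, and the hyperbolic coordinate elsewhere. The estimates extend into the cusp discs by the maximum principle. ∎

For an effective Hecke correspondence $B$, let $\operatorname{mult}B$ be the multiplicity of $D$ in $BD$. Suppose that $B$ involves only isogenies of degree $p^{O(1)}$. Since $h\ge p$, formula (6.1) and Lemma 6.2 give
$$\langle D,BD\rangle\le(\operatorname{mult}B)\,\|D\|^2+O\Big(\frac{\deg B}{pR}\,d_0h\Big).\tag{6.2}$$

**Lemma 6.3.** *Every $x\in D$ satisfies $\|x\|^2\gg h$.*

*Proof.* The modular discriminant gives a sixfold differential $\omega=(t^p+\cdots)(dt/t)^6$. Its divisor on $\mathcal X_H$ is horizontal, and equals
$$\tfrac{p-6}{p-1}\,\Xi-\tfrac5{p-1}\operatorname{div}_0(u)-\mathcal E .$$
Here $\mathcal E$ is the sum of the elliptic points of orders $2$ and $3$, with multiplicities $3$ and $4$.

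By Lemma 6.2, the function $\log\|\omega\|+G_\infty(\cdot,\operatorname{div}\omega)$ is $O(p)$ away from the cusps and elliptic points. Near them it is within $O(p)$ of a harmonic function, so it is $O(p)$ everywhere. Hence
$$-6(x,x)=\tfrac{p-11}{p-1}\,\hat h(x)-(x,\mathcal E)+O(p).$$

Lemma 4.1 gives $\hat h(x)\gg h$. The divisor $\mathcal E$ is pulled back from elliptic divisors on $X_0(p)$, whose Néron–Tate heights are $\lesssim1$ by [MU, §6]. Thus $\|\mathcal E\|^2\lesssim p$. Now (6.1) gives $\|x\|^2+\|x\|\,\|\mathcal E\|\gg h$, and (4.2) finishes the proof. ∎

### 6.2. Main Inequality

Let $\mathbf T$ be a block of length $M$, and put $Z=\bigcup_{b\in G}\langle b\rangle D\times\langle b\rangle D$. When $\mathbf T=\Delta$, $M=1$ and $d_0\ge2$, we also allow $Z$ to be this set with its diagonal points removed. Let $\Theta$ be the mean of $-\langle\mathbf Tx,y\rangle$ over $(x,y)\in Z$.

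**Theorem 6.4.** *Fix $\varepsilon>0$. Suppose that*
$$\frac{p^\varepsilon(1+M/p)}\gamma\le\kappa\le1,\qquad0<\lambda\le\min\Big(\frac12,\frac{\kappa p}{8d_0}\Big),$$
*and that, for a sufficiently large constant $C_0$,*
$$\Theta\ge C_0\big(\kappa h+\lambda\delta h+\lambda d_0+p^\varepsilon\sqrt M\big).$$
*Then*
$$\lambda^2d_0^2\,\Theta\lesssim p\,(1/M+M\kappa^2).$$

The parameter $\lambda$ will be an order of differentiation. What matters is that each derivative costs $\delta h$ rather than $h$.

*Proof.* We may assume that all parameters are rational. Let $m\to\infty$ through sufficiently divisible integers, and put $k=\kappa m$. Define
$$\mathcal L=\mathcal O(\Xi)\boxtimes\mathcal O(\Xi),\qquad\mathcal N=\mathcal L^k(-m\mathbf T),\qquad V=H^0(\mathcal N)\subset H^0(\mathcal L^k).$$

Splitting $u_*\mathcal O_X$ gives a basis $u^ib_j$, with $0\le i\le k-k_j$, of $H^0(k\Xi)$. The $b_j$ and $k_j$ do not depend on $k$, and we scale the $b_j$ to be integral on $\mathcal X_H$. We measure heights of subspaces of $H^0(\mathcal L^k)$ in the product basis, with the Euclidean norm $|\cdot|$ at infinity. In the Weil metric defined by $u$, we have $\sup\|s\|\le e^{o(m)}|s|$.

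**Step 1: the height of $V$.** Write $\mathit\Delta(t)$ for the discriminant series, and put $\Psi=\mathit\Delta(t^p)^p/\mathit\Delta(t)$. Then $u^{p+1}\Psi=\mathit\Delta(t)^p/\mathit\Delta(t^p)$. Both functions are at most $p^{O(p)}$ for $|t|\le1-p^{-10}$, because a $p$-isogeny changes the reduced imaginary part of a period by a factor of at most $p$.

At a pair of rational cusps, expand a basis section and multiply it by $(\Psi(t_1)\Psi(t_2))^{k/(p+1)}$. The result is a series in $\mathbb Z[[t_1,t_2]]$, bounded by $p^{O(k)}$ on that bidisc.

A component $C=\langle b\rangle T_n^\circ$ of $\mathbf T$ has a branch $t_2=t_1^n$. If $s$ vanishes to order $i$ along $C$, then $\frac1{i!}\partial_2^is|_C$ is a section of a line bundle of degree $O((k+i)I\,m(C))$. So it vanishes as soon as that many of its coefficients along the branch vanish.

By Cauchy's estimate, each such coefficient is an integral linear form of height $O((k+i)\log p)$. Sum over $i<mc_C$ and over $C$, and use (5.2). This gives
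$$h(V)\lesssim m^3I\,(1/M+M\kappa^2).\tag{6.3}$$

**Step 2: $V$ separates jets.** By Proposition 5.3, $\frac\kappa2\mathcal L-\mathbf T$ is nef. The divisor $\Sigma=\lambda m\sum_b\langle b\rangle D$ has degree at most $kI/4$. So Kodaira vanishing applies to $\mathcal N$ after subtracting $\Sigma$ from either factor or from both.

By the Koszul complex, $V$ surjects onto $\mathcal N|_{\Sigma\times\Sigma}$. Hence the Taylor coefficients of order less than $\lambda m$ at the points of $Z$ are independent functionals on $V$.

**Step 3: sizes of jets.** Metrize $\mathcal N$ by the model $\mathcal X_H\times\mathcal X_H$ and, at infinity, by
$$\log\|s\|_{\mathcal N}=\log\|s\|+mG_\infty(\mathbf Tx,y).$$
For $s\in V$ and generic $x$, the zeros of $s(x,\cdot)$ other than $m\mathbf Tx$ number at most $kI$. The Poisson–Jensen formula and Lemma 6.2 therefore give
$$\log\|s\|_{\mathcal N}\le\log|s|+O(kp).$$

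On $U_x\times U_y$, this function becomes plurisubharmonic after we add potentials for two forms. The first is the curvature of $\mathcal L^k$, which has a potential of size $O(kp)$. The second is the harmonic $H^1\otimes H^1$ part of the class of $m\mathbf T$. It has a potential of size $O(mp^\varepsilon\sqrt M)$, because differentials of norm one have bounded primitives on a chart and the eigenvalues of $\mathbf T$ are $\lesssim\sqrt M$.

We use the following Schwarz lemma. Let $A,B$ be finite subsets of the unit disc, with Blaschke products $f_A,f_B$. If $\varphi\le0$ is plurisubharmonic on the bidisc, with Lelong number at least $n$ at each point of $A\times B$, then
$$\varphi\le n\log\max(|f_A|,|f_B|).$$
To see this, take the maximum of $\varphi$ over the fibres of $(f_A,f_B)$ and restrict to lines through the origin. On a residue bidisc, the same bound holds for $\varphi=\log|s|$ by Weierstrass division.

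Suppose now that $s\in V$ vanishes to order $n<\lambda m$ on $Z$. Let $(x,y)\in Z$, and let $D_x$ be the translate of $D$ that contains $x$. Apply the Schwarz lemma at every place, with $A$ and $B$ the points of $D_x$ lying in the charts or residue discs around $x$ and $y$.

Consider the Taylor coefficient of $s$ of bidegree $(i,n-i)$ at $(x,y)$, as a linear functional of $s$. By the product formula, the weighted sum of the logarithms of its local norms is at most
$$h_{\mathcal N}(x,y)-i\,(x,D_x)-(n-i)\,(y,D_x)+O\big(kp+nd_0+mp^\varepsilon\sqrt M\big).$$
By (6.1), we have $-(x,D_x)\le\delta h$, and likewise for $y$. Formula (6.1) also gives
$$h_{\mathcal N}(x,y)\le m\langle\mathbf Tx,y\rangle+O(kh).$$

If the diagonal has been removed from $Z$, regard $s$ instead as a section of $\mathcal L^k(-\frac m2\Delta)$. It then vanishes to order $m/2\ge n$ at the missing points, and the estimates hold with $m/2$ in place of $m$.

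In either case, by the hypothesis on $\Theta$, the mean of the bound over $Z$ is at most $-m\Theta/4$.

**Step 4: conclusion.** Impose the vanishing of these Taylor coefficients one at a time, in order of increasing $n$. By Step 2, each one cuts out a hyperplane. Passing to the kernel of a functional changes the height of a subspace by the weighted sum of the logarithms of its local norms.

Heights of subspaces are nonnegative, so $\lambda^2m^3|Z|\,\Theta\ll h(V)$. Since $|Z|\asymp\gamma d_0^2$, the theorem follows from (6.3). ∎

## 7. An Application to Sporadic Points on Modular Curves

We now prove Theorem 1.1, in the following equivalent form.

**Theorem 1.1.** *For every $\eta>0$ and all large $p$, each non-cuspidal point of $X_1(p)$ has degree greater than $p^{7/9-\eta}$.*

Suppose, to the contrary, that $R\ge p^{2/9+\eta}$.

**Lemma 7.1.** *We have $\delta\gtrsim\delta_0:=\min(1,R/\sqrt{d_0})$. In particular, $\delta\gtrsim p^{-1/6}$.*

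*Proof.* Since $d_0\le p/R$, we have $\delta_0\ge p^{-1/6}$. Suppose that $\delta<p^{-2\varepsilon}\delta_0$ for a small fixed $\varepsilon$. By Lemma 6.3, $d_0\ge2$, and the mean of $-\langle x,y\rangle$ over distinct $x,y\in D$ is $\gg h/d_0$.

Apply Theorem 6.4 to $\Delta$ with $\kappa=c/d_0$, where $c$ is a small constant, and with $\lambda=\min(\frac12,p^\varepsilon/(d_0\delta_0))$. The hypotheses hold because $\gamma\asymp Rd_0$ and $h/d_0\gtrsim R^3$. With (4.2), we obtain $\lambda^2d_0R^2\lesssim1$. This fails for both possible values of $\lambda$. ∎

Now fix $\varepsilon>0$, small in terms of $\eta$. Call a quantity *negligible* if it is $O(p^{-\varepsilon/20}\|D\|^2)$. Since $\delta R\gtrsim p^{1/18}$, the error term in (6.2) is negligible whenever $\deg B\le p^{1+O(\varepsilon)}$. Put
$$Y=\begin{cases}p^{1+\varepsilon}&\text{if }d_0>p^{1/9},\\ p^{3/4}&\text{otherwise.}\end{cases}$$

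**Lemma 7.2.** *Every block of length $M$, with $p^{1/2-5\varepsilon}\le M\le Yp^{2\varepsilon}$, satisfies $\langle D,\mathbf TD\rangle\ge-p^{-2\varepsilon}\|D\|^2$.*

*Proof.* Otherwise $\Theta\ge p^{-2\varepsilon}\delta h/d_0$. Note that $\delta h/d_0\gtrsim\delta R^3\gtrsim p^{1/2+3\eta}$. So Theorem 6.4 applies with $\kappa=p^{5\varepsilon}/\gamma$ and $\lambda=p^{-3\varepsilon}/d_0$. With (4.2), it gives
$$\frac{\delta R^2}{d_0}\le p^{O(\varepsilon)}\Big(p^{-1/2}+\frac Y{R^2d_0^2}\Big).$$

The left side is $\gtrsim p^{-1/2+3\eta}$, so we must have $\delta d_0R^4\le p^{O(\varepsilon)}Y$. But $R^4\ge p^{8/9+4\eta}$. Lemma 7.1 gives $\delta d_0\gtrsim p^{1/9}$ if $d_0>p^{1/9}$, and $\delta d_0\gtrsim1$ otherwise. Both cases are contradictory. ∎

Put $z=(\log p)^{3/2}$. Call an integer *smooth* if all its prime factors are at most $z$, and *rough* if none is. Let
$$F=\sum_{e\text{ smooth}}\frac{T_e}e,$$
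and let $F_0$ be the part of this sum with $e\le p^\varepsilon$. By Rankin's trick, the operator norms satisfy $\|F\|\lesssim1$ and $\|F-F_0\|\lesssim p^{-\varepsilon/10}$. We separate these primes in order to control the set $W$ of Lemma 6.1.

**Lemma 7.3.** *We have $\|FD\|^2\ge(\log z)^{-O(1)}\|D\|^2$.*

*Proof.* Put $S=\sum_{q\le z}T_q/q$ and $\sigma=\sum_{q\le z}1/q$, where $q$ is prime. On each eigenspace, the Euler product gives $\log|F|^2=2\operatorname{Re}S+O(\sigma)$. By (3.1), (6.2) and Lemma 6.1, we have $\|SD\|\ll\sigma\|D\|$. Now apply Jensen's inequality to the spectral measure of $D$. ∎

For $y>0$, put $A_y=\sum_ne^{-2\pi n/y}T_n/n$. The functional equation gives
$$L(f,1)=A_y(f)+\epsilon_f\overline{A_{p/y}(f)},\qquad|\epsilon_f|=1.$$
Let $\boldsymbol\epsilon$ be the operator with eigenvalues $\epsilon_f$. By Theorem 3.1,
$$A_yD=-\boldsymbol\epsilon A_{p/y}^tD\qquad\text{for all }y>0.\tag{7.1}$$
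We will use this identity twice.

**Lemma 7.4.** *The quantity $\langle F_0D,A_YD\rangle$ is negligible.*

*Proof.* If $Y=p^{1+\varepsilon}$, then the right side of (7.1) is exponentially small. So assume that $d_0\le p^{1/9}$. Then $\delta\gtrsim1$ and $p/Y=p^{1/4}$.

Let $\bar D$ be the image of $D$ on $X_0(p)$. By (6.2),
$$\|\bar D\|^2=\sum_{a\in G}\langle D,\langle a\rangle D\rangle\ll\|D\|^2.$$
We also have $\|A_{p/Y}\|\lesssim p^{1/8}$. So the forms with trivial character contribute $\lesssim p^{1/8}\|\bar D\|^2/\gamma$, which is negligible.

For a form with character $\chi\ne1$, the root number is a Gauss sum times $\bar a_p/p$. We may therefore replace $\boldsymbol\epsilon$ by $p^{-1}\sum_{a\in G}g_a\langle a\rangle U^t$, where the $g_a$ are Gauss periods, up to sign, and $|g_a|\le\sqrt p$.

Put $B=F_0^tU^tA_{p/Y}^t$. It is effective, of degree at most $p^{5/4+O(\varepsilon)}$. By Lemma 6.1, every $\langle a\rangle B$ has multiplicity zero, so (6.2) bounds each number $\langle D,\langle a\rangle BD\rangle$ from above.

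The sum of these numbers is $\langle\bar D,B\bar D\rangle$. Its absolute value is $\lesssim p^{1/8}\|D\|^2$, because $U^2=1$ on $J_0(p)$. Hence
$$p^{-1/2}\sum_a|\langle D,\langle a\rangle BD\rangle|\le p^{O(\varepsilon)}\big(d_0p^{-1/4}+p^{-3/8}\big)\|D\|^2,$$
which is negligible. ∎

*Proof of Theorem 1.1.* **The first relation.** Split the sum $A_Y$ in Lemma 7.4 according to the index $n$.

- The smooth $n$ contribute $\|FD\|^2$, up to a negligible error.
- The terms with $p\mid n$ or $n>Y\log^2p$ are negligible, by the bound for $|a_n|$.
- Consider the remaining terms with $n>p^{1/2-3\varepsilon}$. After composition with $F_0^t$, they split by (3.1) into $\lesssim p^\varepsilon$ blocks to which Lemma 7.2 applies. So their contribution is bounded below by a negligible quantity.

What is left is the effective correspondence
$$Q=\sum\frac{e^{-2\pi bk/Y}}{abk}\,T_a^tT_bT_k.$$
The sum is over smooth $a\le p^\varepsilon$, smooth $b$, and rough $k>1$, with $bk\le p^{1/2-3\varepsilon}$. We conclude that
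$$\langle D,QD\rangle\le-\|FD\|^2+\text{negligible}.\tag{7.2}$$

**The second relation.** Take norms in (7.1) with $y=2\sqrt p$. This removes the root number and gives $\langle D,\mathcal KD\rangle=0$, where
$$\mathcal K=\sum_{n,n'}\frac{T_{n'}^tT_n}{nn'}\,\psi\Big(\frac{n+n'}{\sqrt p}\Big),\qquad\psi(x)=e^{-\pi x}-e^{-4\pi x}\ge0.$$
Discard the exponentially small terms with $n+n'>p^{1/2+\varepsilon}$. Then $\mathcal K$ is effective, of degree $O(p)$.

Put
$$\varrho(y)=\sum_{r\text{ rough}}\frac{\psi(ry/\sqrt p)}r.$$
We always have $\varrho(y)\ll1$. For $y\le p^{1/2-2\varepsilon}$, the sieve of Eratosthenes with Rankin's trick gives
$$\varrho(y)=\varrho_0+O(p^{-\varepsilon/2}),\qquad\varrho_0=\log4\prod_{q\le z}\Big(1-\frac1q\Big)\gg\frac1{\log z}.$$

Expand $\mathcal K$ by (3.1) into terms $\langle a\rangle T_\nu$. The terms with a given $\nu$ have total coefficient $O(\tau(\nu)/\nu)$. Those with $\nu$ smooth add up to
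$$\mathcal K_0=\sum_{a,b\text{ smooth}}\varrho(a+b)\,\frac{T_a^tT_b}{ab}.$$
Hence $\langle D,\mathcal K_0D\rangle=\varrho_0\|FD\|^2$, up to a negligible error.

For rough $r$ and $k$, the product $T_r^tT_{rk}$ contains $rT_k$. So the pairs $(n',n)=(ar,brk)$ supply $T_a^tT_bT_k$ with coefficient $\varrho(a+bk)/(abk)$. The reversed pairs supply its transpose. Therefore
$$\mathcal K=\mathcal K_0+\tfrac34\varrho_0\,(Q+Q^t)+\mathcal K_1,$$
where $\mathcal K_1$ is effective and involves only non-smooth $\nu$.

It remains to bound $\operatorname{mult}\mathcal K_1$. Let $\mathcal S$ be the set of largest prime factors of the elements of $W$. By row reduction over $\mathbb F_2$, we have $|\mathcal S|\le\log_2d$, and an element of $W$ is determined by its prime factors in $\mathcal S$. Thus
$$\sum_{w\in W}\frac{\tau(w)}w\le\prod_{q\in\mathcal S}\Big(1+\frac2q\Big)\ll(\log\log p)^2.$$
Restricting this sum to non-smooth $w$ gains a factor $O(|\mathcal S|/z)$. Also $\sum\tau(l^2)/l^2\ll z^{-1/2}$, when summed over non-smooth $l$. By Lemma 6.1,
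$$\operatorname{mult}\mathcal K_1\ll(\log p)^{-1/3}.$$

Combining these estimates with (6.2) and (7.2), we find
$$0=\langle D,\mathcal KD\rangle\le-\tfrac12\varrho_0\|FD\|^2+O\big((\log p)^{-1/3}\|D\|^2\big).$$
By Lemma 7.3, $\varrho_0\|FD\|^2\ge(\log\log p)^{-O(1)}\|D\|^2$. By Lemma 7.1, $\|D\|>0$. So the right side is negative for large $p$, a contradiction. ∎

## References

[Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, Internat. Math. Res. Notices (1996).

[BG] L. Borisov and P. Gunnells, *Toric modular forms and nonvanishing of L-functions*, J. Reine Angew. Math. 539 (2001).

[Bo] A. Bourdon, *On the finiteness of isolated $j$-invariants for $X_1(N)$*, arXiv:2608.19354.

[CP] P. L. Clark and P. Pollack, *The truth about torsion in the CM case*, C. R. Math. Acad. Sci. Paris 353 (2015).

[DKSS] M. Derickx, S. Kamienny, W. Stein and M. Stoll, *Torsion points on elliptic curves over number fields of small degree*, Algebra Number Theory 17 (2023).

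[HS] M. Hindry and J. Silverman, *Sur le nombre de points de torsion rationnels sur une courbe elliptique*, C. R. Acad. Sci. Paris 329 (1999).

[Ka] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[LR] Á. Lozano-Robledo, *Uniform boundedness in terms of ramification*, Res. Number Theory 4 (2018).

[Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

[MU] P. Michel and E. Ullmo, *Points de petite hauteur sur les courbes modulaires $X_0(N)$*, Invent. Math. 131 (1998).

[Sm] H. Smith, *Ramification in division fields and sporadic points on modular curves*, arXiv:1810.04809.

[Tu] G. C. Turcas, *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.

[Ya] J. W. Yap, *A new proof of Merel's uniform boundedness theorem*, arXiv:2611.39721.
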